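\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Commuting nilpotent operators and Weitzenb\"ock's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a finite dimensional rational representation of the additive group over a field of characteristic $p>0$. We prove that the ring of invariants $k[V]^{\Ga}$ is finitely generated, so that Weitzenb\"ock's theorem holds in every characteristic. The commuting $p$-nilpotent operators which define $V$ determine a canonical filtration whose associated graded space is an $SL_2$-module, and we show that the semi-invariants of this module lift to invariants of $V$ after being raised to a power of $p$. As a consequence, Hilbert's fourteenth problem has a positive answer for every linear algebraic group whose unipotent radical has dimension at most one.
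\end{abstract}

\maketitle

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $V$ be a finite dimensional rational module for the additive group $\Ga$. An element $t \in \Ga$ acts on $V$ as
$$\exp(tX_0)\exp(t^pX_1)\cdots \exp(t^{p^{r-1}}X_{r-1}),$$
where the $X_i$ are commuting operators with $X_i^p=0$. This parametrization appears in the work of Suslin, Friedlander, and Bendel \cite{SFB}, and Sobaje \cite{So} extended it to the infinitesimal one-parameter subgroups of reductive groups in pretty good characteristic. In characteristic $0$ there is only one operator, and the action extends to $SL_2$. That is the basis of Seshadri's proof \cite{Ses} of Weitzenb\"ock's theorem \cite{W}, which states that $k[V]^{\Ga}$ is a finitely generated algebra. In characteristic $p$ the action need not extend to $SL_2$, or even to a Borel subgroup of it, and it has been a long-standing question whether the theorem remains true (see \cite{Fa}, \cite{DM}, \cite{Fr}).

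We prove that it does, for every $V$ and every $p$ (Theorem \ref{main}). More generally, let $H$ be a subgroup scheme of a reductive group $G$ over any field of characteristic $p$, and suppose that the geometric unipotent radical of $H$ has dimension at most one. We show that $A^H$ is finitely generated for every finitely generated commutative $G$-algebra $A$ (Theorem \ref{general}). We also show that the null cone of a $\Ga$-module is a linear subspace, and that every one-parameter additive subgroup of $G$ degenerates to one which comes from $SL_2$.

The earlier positive results known to us concern special modules. Seshadri's argument applies when the action extends to $SL_2$, and Fauntleroy \cite{Fa} treated the modules whose fixed points form a hyperplane. Kurano \cite{Ku} and Dufresne and Maurischat \cite{DM} proved finite generation for characteristic $p$ analogues of the standard non-linear counterexamples. On the other hand, if $t,t^p,t^{p^2}$ are replaced by three independent parameters then finite generation can fail, as shown by Mukai \cite{Mu} over $\mathbb{C}$ and by Totaro \cite{T} over arbitrary fields. We also recall that a six-dimensional counterexample for $\Ga$ itself was announced in a preprint of Maguire \cite{Ma}. We have not examined that argument. Its conclusion is incompatible with Theorem \ref{main}, of which we give a complete proof below.

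As in \cite{So}, we study a one-parameter subgroup through its sequence of commuting operators. We compare it with a root subgroup of $SL_2$ by giving the $i$-th operator the weight $2p^i$. In \cite[Proposition 4.3]{So} these weights force two one-parameter subgroups to coincide. For an arbitrary module there is no such grading, and we use a filtration in its place. It is found by minimizing a norm, in the spirit of Kempf \cite{Ke}, using modifications like those of Langton \cite{L}, and it is an analogue of the monodromy filtration of a nilpotent operator. Invariants are then produced as determinants. This step is modelled on Haboush's use of the Steinberg module \cite{H}, although no reductive group acts on our modules.

Section 1 fixes notation and lists the results that we quote. The filtration is constructed in Section 2, and in Section 3 we lift invariants and prove finite generation. The consequences for subgroups of reductive groups are collected in Section 4.

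\section{Preliminaries and Notation}

Except in Theorem \ref{general}, the field $k$ is algebraically closed of characteristic $p>0$. Modules are rational and finite dimensional, while algebras are commutative and carry rational actions. We write $S(M)=\bigoplus_d S^d(M)$ for the symmetric algebra, so that $k[V]=S(V^*)$.

The action of $\Ga$ on a module $M$ is given by a polynomial
$$g(t)=\sum_{j\ge 0} D_jt^j \in \text{End}(M)[t], \qquad g(s+t)=g(s)g(t), \qquad D_0=1.$$
Set $X_i=D_{p^i}$. This is the action of the generator $u_i$ of $Dist(\Ga)$ in the notation of \cite[\S 1]{So}. The $X_i$ commute, satisfy $X_i^p=0$, and are almost all zero. If $j=\sum_i j_ip^i$ with $0\le j_i<p$, then
\begin{equation}\label{digits}
D_j=\prod_i \frac{X_i^{j_i}}{j_i!}, \qquad \text{that is,} \qquad g(t)=\prod_i \exp(t^{p^i}X_i),
\end{equation}
where $\exp$ is the exponential series truncated after degree $p-1$. Conversely, every such sequence of operators defines a $\Ga$-module.

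In $SL_2$ we put
$$x_+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad x_-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad \tau(c)=\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
and note that
\begin{equation}\label{bruhat}
x_-(1)=x_+(1)\,w\,x_+(1).
\end{equation}
Let $U=x_-(\Ga)$, which we identify with $\Ga$, and let $B$ be the lower triangular Borel subgroup. A $B$-module is the same thing as a graded space $N=\bigoplus_{m\in\mathbb{Z}}N_m$ with a $\Ga$-action for which $X_iN_m\subseteq N_{m-2p^i}$. Here $\tau(c)$ acts on $N_m$ by $c^m$. For $N \neq 0$ we denote the average weight by
$$\mu(N)=\frac{1}{\dim N}\sum_m m\dim N_m.$$

The functor $N\mapsto SL_2\times^BN$ is an equivalence from $B$-modules to $SL_2$-equivariant vector bundles on $SL_2/B=\mathbb{P}^1$ (see \cite[I.5]{J}). The $B$-stable line in the natural module has weight $-1$ and gives $\cO(-1)$. Hence the bundle attached to $N$ has slope $\mu(N)$.

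We will use the following standard facts on finite generation, for which \cite{G} is a general reference.

\begin{enumerate}
\item[(F1)] If a linear algebraic group $G$ with reductive identity component acts on a finitely generated algebra $A$, then $A^G$ is finitely generated (Nagata \cite{N}, Haboush \cite{H}).
\item[(F2)] If $H$ is a closed subgroup of $G$ and $A$ is a $G$-algebra, then $A^H\cong(A\otimes k[G]^H)^G$. Since $k[SL_2]^U$ is a polynomial ring in two variables, it follows that $A^U$ is finitely generated for every finitely generated $SL_2$-algebra $A$.
\item[(F3)] If a finitely generated algebra is integral over a subalgebra, then the subalgebra is finitely generated.
\end{enumerate}

A \textit{filtration} of a module $M$ is an increasing sequence of subspaces $W_m=W_mM$, $m\in\mathbb{Z}$, equal to $0$ for $m\ll0$ and to $M$ for $m\gg0$. We write $\gr_mM=W_m/W_{m-1}$. The image in $\gr_m M$ of an element of $W_m$ is its \textit{symbol} in weight $m$, and may be zero. We give $S^d(M)$ the product filtration, so that $\gr S(M)=S(\gr M)$. The dual is filtered by $W_mM^*=(W_{-m-1}M)^{\perp}$.

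\section{Commuting Nilpotent Operators and Weight Filtrations}

We begin by describing what prevents a $B$-module from extending to $SL_2$.

\begin{lemma}\label{slope}
Let $N$ be a $B$-module which is not the restriction of an $SL_2$-module. Then $N$ has a non-zero submodule $N'$ with $\mu(N')\ge1$, or a non-zero quotient $Q$ with $\mu(Q)\le-1$.
\end{lemma}

\begin{proof}
By Grothendieck's theorem, $\cE=SL_2\times^BN$ is a direct sum of line bundles on $\mathbb{P}^1$. For an integer $b$, let $\cE_{\ge b}$ be the sum of the summands of degree at least $b$. It is the image of the equivariant map $H^0(\cE(-b))\otimes\cO(b)\to\cE$. It is therefore an equivariant subbundle, and comes from a submodule of $N$.

If $\cE_{\ge1}\neq0$, it has slope at least $1$ and provides $N'$. If $\cE/\cE_{\ge0}\ne0$, it has slope at most $-1$ and provides $Q$. Otherwise $\cE$ is a trivial vector bundle. In that case evaluation at the base point is a $B$-isomorphism from the $SL_2$-module $H^0(\cE)$ to $N$, contrary to assumption.
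\end{proof}

Call a filtration of a $\Ga$-module $M$ \textit{admissible} if
$$X_iW_m\subseteq W_{m-2p^i}\qquad\text{for all } i \text{ and } m.$$
By (\ref{digits}) this is equivalent to $D_jW_m\subseteq W_{m-2j}$ for all $j$ and $m$. In other words, $g(t)$ preserves the filtration of $M[t]$ in which $t$ has weight $2$. The $X_i$ then induce commuting $p$-nilpotent operators of degree $-2p^i$ on $\gr M$, and these make $\gr M$ into a $B$-module.

\begin{defn}
A \textit{weight filtration} of a $\Ga$-module $M$ is an admissible filtration for which the $B$-module $\gr M$ is the restriction of an $SL_2$-module.
\end{defn}

Since $g(t)$ acts on $S(M)[t]$ by algebra automorphisms, an admissible filtration of $M$ induces one on $S^d(M)$, and $\gr S^d(M)=S^d(\gr M)$ as $B$-modules. Thus a weight filtration of $M$ induces a weight filtration of each $S^d(M)$. The same is true for $M^*$.

\begin{thm}\label{exists}
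Every $\Ga$-module has a weight filtration.
\end{thm}

\begin{proof}
Choose $r$ with $X_i=0$ for $i\ge r$. The $X_i$ are commuting and nilpotent, so there is a basis $e_1,\dots,e_n$ of $M$ such that each $X_ie_a$ is a combination of the $e_b$ with $b<a$. Giving $e_a$ the weight $2p^ra$ defines an admissible filtration. Among all admissible filtrations we may therefore choose one, $W$, which minimizes the non-negative integer
$$\|W\|=\sum_m m^2\dim \gr_mM.$$

Let $N$ be a $B$-submodule of $\gr M$, with quotient $Q$. Define $W'_m$ to be the preimage of $N_{m+1}$ under $W_{m+1}\to\gr_{m+1}M$. We have $W_m\subseteq W'_m\subseteq W_{m+1}$, so $W'$ is a filtration. It is admissible because $N$ is stable under the operators induced by the $X_i$. The shifted filtration $W''_m=W'_{m-1}$ is then admissible as well.

As $W'_m/W_m\cong N_{m+1}$ and $W_m/W'_{m-1}\cong Q_m$, the passage from $W$ to $W'$ lowers the weights of $N$ by $1$ and leaves those of $Q$ unchanged. The passage from $W$ to $W''$ raises the weights of $Q$ by $1$ and leaves those of $N$ unchanged. Hence, for $N\neq 0$ and $Q\neq 0$ respectively,
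$$\|W'\|-\|W\|=(1-2\mu(N))\dim N,\qquad \|W''\|-\|W\|=(1+2\mu(Q))\dim Q.$$
By minimality, every non-zero submodule of $\gr M$ has average weight at most $1/2$, and every non-zero quotient has average weight at least $-1/2$. Lemma \ref{slope} now shows that $\gr M$ extends to $SL_2$.
\end{proof}

Fix a weight filtration of $M$, and write $\overline{M}=\gr M$. We next show that it controls the behavior of $g(z)$ as $z\to\infty$. For $l\in\mathbb{Z}$ put
$$\overline{M}_{\ge l}=\overline{M}_l\oplus\overline{M}_{l+2}\oplus\cdots,\qquad \overline{M}_{\le l}=\overline{M}_l\oplus\overline{M}_{l-2}\oplus\cdots,$$
and let $\overline{M}^{[l]}$ be the sum of all weight spaces having the parity of $l$. The element $x_+(1)$ preserves $\overline{M}_{\ge l}$ and $\overline{M}^{[l]}$, and $w$ carries $\overline{M}_{\ge l}$ onto $\overline{M}_{\le -l}$. By (\ref{bruhat}), the automorphism $x_+(1)$ of $\overline{M}^{[n]}$ therefore carries the pair of subspaces $(\overline{M}_{\le-n},\overline{M}_{\ge n-2r})$ to the pair $(x_-(1)\overline{M}_{\ge n},\overline{M}_{\ge n-2r})$. It follows that, for integers $n$ and $r$,
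\begin{align}
x_-(1)\overline{M}_{\ge n}+\overline{M}_{\ge n-2r}&=\overline{M}^{[n]} &&\text{if } n\le r+1,\label{sum}\\
x_-(1)\overline{M}_{\ge n}\cap\overline{M}_{\ge n-2r}&=0 &&\text{if } n>r.\label{meet}
\end{align}
In particular, (\ref{meet}) with $r=0$ shows that a non-zero $U$-invariant weight vector in $\overline{M}$ has weight at most $0$.

Now let $\cM=M[z,z^{-1}]$, and define
$$\cM_{\le r}=\bigoplus_{i\le r}z^iM,\qquad \cW_n=\bigoplus_{i\in\mathbb{Z}}z^iW_{n-2i}.$$
Thus $\cM_{\le r}$ consists of the Laurent polynomials of degree at most $r$, and $\cW$ is obtained from $W$ by giving $z$ the weight $2$. The operator $g(z)$ preserves each $\cW_n$. Setting $z=1$ identifies $\cW_n/\cW_{n-1}$ with $\overline{M}^{[n]}$. Under this identification $g(z)$ induces $x_-(1)$, and the image of $\cW_n\cap\cM_{\le r}$ is $\overline{M}_{\ge n-2r}$.

\begin{lemma}\label{laurent}
Let $n$ and $r$ be integers.
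\begin{enumerate}
\item If $n\le r+1$, then $\cW_n\subseteq g(z)(\cW_n\cap\cM_{\le0})+\cM_{\le r}$.
\item If $h\in\cM_{\le0}$ and $g(z)h\in\cM_{\le r}$, then $h\in\cW_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We fix $r$ and use induction on $n$. For $n\ll0$ we have $\cW_n\subseteq\cM_{\le r}$, because $W_m=0$ for $m\ll0$. Let $n\le r+1$ and $y\in\cW_n$. By (\ref{sum}) there are $a\in\cW_n\cap\cM_{\le0}$ and $b\in\cW_n\cap\cM_{\le r}$ with $y-g(z)a-b\in\cW_{n-1}$. The inductive hypothesis applies to this difference.

(2) Suppose that $h\ne0$, and let $n$ be minimal with $h\in\cW_n$. The symbol $\bar h$ is a non-zero element of $\overline{M}_{\ge n}$. Since $g(z)h\in\cW_n\cap\cM_{\le r}$, we also have $x_-(1)\bar h\in\overline{M}_{\ge n-2r}$. By (\ref{meet}), $n\le r$.
\end{proof}

For $h\in\cM_{\le0}$, we write $h(\infty)$ for its constant term.

\begin{prop}\label{unique}
The weight filtration of $M$ is unique, and is given by
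$$W_r=\{h(\infty) \mid h\in\cM_{\le0},\ g(z)h\in\cM_{\le r}\}.$$
\end{prop}

\begin{proof}
The right side lies in $W_r$ by Lemma \ref{laurent}(2). Conversely, let $v\in W_r$. Then $zg(z)v\in\cW_{r+2}$. Lemma \ref{laurent}(1), with $r+1$ in place of $r$, gives $zg(z)v=g(z)a+b$ with $a\in\cM_{\le0}$ and $b\in\cM_{\le r+1}$. The element $h=v-z^{-1}a$ satisfies $h(\infty)=v$ and $g(z)h=z^{-1}b\in\cM_{\le r}$.
\end{proof}

We end the section with a module for which the filtration cannot be replaced by a grading.

\begin{ex}\label{four}
Let $M$ have basis $a_1,a_2,b_1,b_2$, where $a_1,a_2$ are invariant and
$$g(t)b_1=b_1+t^pa_1,\qquad g(t)b_2=b_2+(t+t^p)a_2.$$
The operator $X_1-X_0$ has rank one. If the action extended to $B$, then this operator would be conjugate to $c^{-2p}X_1-c^{-2}X_0$ for all $c\neq0$, whereas the latter has rank two for general $c$. So there is no such extension. The weight filtration gives the $a_i$ weight $-p$ and the $b_i$ weight $p$. The operator $X_0$ induces zero on $\gr M$, which is the sum of two copies of the Frobenius twist of the natural module.
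\end{ex}

\section{Invariants of the Additive Group}

The symbol of a $\Ga$-invariant is $U$-invariant. The key step is the following partial converse.

\begin{prop}\label{lift}
Let $M$ be a $\Ga$-module with its weight filtration, and let $f\in\gr_mM$ be $U$-invariant. If $q$ is a sufficiently large power of $p$, then there is a $\Ga$-invariant element $F\in W_{qm}S^q(M)$ whose symbol is $f^q\in S^q(\gr M)$.
\end{prop}

\begin{proof}
We may assume that $f\neq0$, so that $m\le0$. Let $v\in W_m$ have symbol $f$. Since $x_-(1)f=f$, we have $g(z)v-v\in\cW_{m-1}$. By Lemma \ref{laurent}(1) with $r=0$, we can write
$$g(z)v-v=g(z)a+b,\qquad a\in\cW_{m-1}\cap\cM_{\le0},\quad b\in\cM_{\le0}.$$
Put $h=v-a$. Then both $h$ and $g(z)h=v+b$ lie in $\cM_{\le0}$.

Let $q$ be any power of $p$ for which $z^{q-1}h$ is a polynomial in $z$. Then
$$P(z)=z^{q-1}h \qquad\text{and}\qquad P'(z)=g(z)P(z)$$
are both polynomials of degree less than $q$ with coefficients in $M$. Define
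$$\psi(t_1,t_2)=g(t_1)P(t_1-t_2)\in M[t_1,t_2].$$
This expression shows that $\psi$ has degree less than $q$ in $t_2$. Since $g(t_1)=g(t_2)g(t_1-t_2)$, we also have
$$\psi(t_1,t_2)=g(t_2)P'(t_1-t_2),$$
so $\psi$ has degree less than $q$ in $t_1$. We may thus write
$$\psi=\sum_{0\le i,j<q}\psi_{ij}\,t_1^it_2^j,\qquad \psi_{ij}\in M,$$
and form the determinant $\Delta=\det(\psi_{ij})\in S^q(M)$.

We first check that $\Delta$ is invariant. For $c\in k$, the definition of $\psi$ gives
$$g(c)\psi(t_1,t_2)=\psi(t_1+c,t_2+c).$$
Let $A(c)$ be the matrix of the substitution $t\mapsto t+c$ on the polynomials of degree less than $q$. It is triangular with diagonal entries $1$. The identity above says that
$$\big(g(c)\psi_{ij}\big)=A(c)\,(\psi_{ij})\,A(c)^{T}.$$
As $g(c)$ is an algebra automorphism of $S(M)$, taking determinants gives $g(c)\Delta=\Delta$.

To compute the symbol of $\Delta$, filter $M[t_1,t_2]$ by giving $t_1$ and $t_2$ the weight $2$. Because $a\in\cW_{m-1}$, the polynomial $P(t_1-t_2)$ has weight at most $m+2(q-1)$, and its symbol in this weight is $(t_1-t_2)^{q-1}f$. The operator $g(t_1)$ preserves the filtration and induces $x_-(t_1)$, which fixes $f$. So $\psi$ has the same symbol. Since $q$ is a power of $p$,
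$$(t_1-t_2)^{q-1}=\frac{t_1^q-t_2^q}{t_1-t_2}=\sum_{i+j=q-1}t_1^it_2^j.$$
Therefore $\psi_{ij}\in W_{m+2(q-1-i-j)}$, and its symbol in this weight is $f$ if $i+j=q-1$ and $0$ otherwise.

For any permutation $\sigma$ of $\{0,\dots,q-1\}$ we have $\sum_i(q-1-i-\sigma(i))=0$. Hence every term $\prod_i\psi_{i,\sigma(i)}$ of the determinant lies in $W_{qm}S^q(M)$. Its symbol is zero unless $\sigma(i)=q-1-i$ for all $i$, in which case it is $f^q$. Thus one of $\pm\Delta$ is the required element $F$.
\end{proof}

\begin{ex}
Let $p=3$, and let $M$ have basis $v_{-3},v_0,v_3$, with $v_{-3}$ invariant and
$$g(t)v_0=v_0+tv_{-3},\qquad g(t)v_3=v_3+t^3v_{-3}.$$
The subscripts give the weight filtration. The symbol $f$ of $v_0$ is $U$-invariant, but is not the symbol of an invariant of $M$. In the proof above we can take $h=v_0-z^{-2}v_3$ and $q=3$. Then
$$(\psi_{ij})=\begin{pmatrix}-v_3&0&v_0\\0&v_0&v_{-3}\\v_0&v_{-3}&0\end{pmatrix},\qquad -\Delta=v_0^3-v_{-3}^2v_3,$$
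and $-\Delta$ is visibly an invariant with symbol $f^3$.
\end{ex}

We can now prove our main result.

\begin{thm}\label{main}
For every finite dimensional rational $\Ga$-module $V$, the algebra $k[V]^{\Ga}$ is finitely generated.
\end{thm}

\begin{proof}
Let $M=V^*$ and $R=S(M)^{\Ga}$. By Theorem \ref{exists}, $M$ has a weight filtration, and this induces a weight filtration of each $S^d(M)$. Let $R_d=R\cap S^d(M)$, and form
$$\gr R=\bigoplus_{d,m}\,(R_d\cap W_m)/(R_d\cap W_{m-1})\ \subseteq\ S(\gr M).$$
This is a subalgebra of $R'=S(\gr M)^U$, and both algebras are bigraded by degree and weight. As $\gr M$ is an $SL_2$-module, $R'$ is finitely generated by (F2).

Let $f\in R'$ have degree $d$ and weight $m$. Proposition \ref{lift}, applied to the module $S^d(M)$, gives a power $q$ of $p$ and an invariant in $W_{qm}S^q(S^d(M))$ with symbol $f^q$. The multiplication map $S^q(S^d(M))\to S^{qd}(M)$ is $\Ga$-equivariant, respects the filtrations, and induces multiplication on the associated graded spaces. Hence $f^q\in\gr R$. It follows that $R'$ is integral over $\gr R$, and so $\gr R$ is finitely generated by (F3).

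Choose homogeneous elements $F_1,\dots,F_s\in R$ whose symbols generate $\gr R$. Every element of $R_d\cap W_m$ is congruent, modulo $R_d\cap W_{m-1}$, to a polynomial in $F_1,\dots,F_s$. For fixed $d$ we have $W_mS^d(M)=0$ when $m\ll0$. By induction on $m$, the elements $F_1,\dots,F_s$ generate $R$.
\end{proof}

\begin{remark}
The inclusion $\gr R\subseteq R'$ can be strict. In Example \ref{four}, the quadric $y=a_2b_1-a_1b_2$ has $SL_2$-invariant symbol, but $g(t)y=y-ta_1a_2$. The quadrics of lower weight are all invariant, so they cannot be used to correct $y$. The element $y^p+a_1^{p-1}a_2^pb_1$ is invariant, and its symbol is that of $y^p$.
\end{remark}

The same method determines the \textit{null cone} of $V$, that is, the common zero set of the homogeneous invariants of positive degree. In characteristic $0$ the answer is known, and follows from the $SL_2$-action.

\begin{prop}
The null cone of a $\Ga$-module $V$ is the linear subspace $W_{-1}V$.
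\end{prop}

\begin{proof}
Let $F\in W_mS^d(V^*)$ and $v\in W_lV$, with symbols $\bar F$ and $\bar v$. Computing in a basis adapted to the filtration, we see that $F(v)=0$ if $m+dl<0$, and that $F(v)=\bar F(\bar v)$ if $m+dl=0$. Every invariant lies in $W_0S^d(V^*)$, since a non-zero $U$-invariant weight vector has weight at most $0$. So the homogeneous invariants of positive degree vanish on $W_{-1}V$.

Now suppose that $v\notin W_{-1}V$, so that $v$ has a non-zero symbol $\bar v$ in some weight $l\ge0$. Let $e\in k^2$ be a non-zero $U$-fixed vector. A cocharacter $\nu$ of $SL_2$ with $\lim_{c\to0}\nu(c)e=0$ is $U$-conjugate to a negative multiple of $\tau$. The vectors of $\gr V$ which it sends to $0$ in the limit therefore form the $U$-stable subspace $\bigoplus_{m<0}\gr_mV$, and this does not contain $\bar v$. By the Hilbert--Mumford criterion \cite{MFK}, there is a homogeneous $SL_2$-invariant polynomial $\Phi$ of positive degree on $\gr V\oplus k^2$ with $\Phi(\bar v,e)\ne0$.

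The function $\Phi(-,e)$ is $U$-invariant and vanishes at $0$. It thus has a bihomogeneous component $f$, of some degree $d>0$, with $f(\bar v)\ne0$. The weight of $f$ is necessarily $-dl$. As in the proof of Theorem \ref{main}, some power $f^q$ is the symbol of an invariant $F$, and then $F(v)=f(\bar v)^q\ne0$.
\end{proof}

\section{Subgroups of Reductive Groups}

In this section $G$ is a connected reductive group. We will use the fact that if $G$ is a closed subgroup of $GL_n$, then $GL_n/G$ is affine \cite{R}. The first result follows from Theorem \ref{main} by standard reductions (compare \cite{G}).

\begin{thm}\label{general}
Let $k$ be any field of characteristic $p>0$, and let $H$ be a closed subgroup scheme of a connected reductive $k$-group $G$. Suppose that the unipotent radical of $(H_{\bar k})_{\mathrm{red}}$ has dimension at most one. Then $A^H$ is finitely generated for every finitely generated $G$-algebra $A$.

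In particular, if $H$ is any affine group scheme of finite type over $k$ satisfying this condition, then $k[V]^H$ is finitely generated for every finite dimensional $H$-module $V$.
\end{thm}

\begin{proof}
Invariants commute with field extension, and finite generation descends, so we may take $k$ to be algebraically closed. Let $N$ be the unipotent radical of $H_{\mathrm{red}}$. It is trivial or isomorphic to $\Ga$.

Embed $G$ in $\Gamma=GL_n$. Right multiplication is a linear action of $N$ on the space $M_n$ of matrices, and it fixes the determinant. By Theorem \ref{main}, the algebra $k[\Gamma]^N=k[M_n]^N[\det^{-1}]$ is finitely generated. The quotient map $\Gamma\to\Gamma/G$ is a flat morphism of affine varieties, and $\Gamma\times_{\Gamma/G}\Gamma\cong\Gamma\times G$. Since invariants commute with flat base change,
$$k[\Gamma]\otimes_{k[\Gamma/G]}k[\Gamma]^N\cong k[\Gamma]\otimes k[G]^N.$$
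The left side is finitely generated, and $k[G]^N$ is a quotient of the right side. So $k[G]^N$ is finitely generated.

By (F2) and (F1), $A^N$ is finitely generated. The group $H_{\mathrm{red}}/N$ has reductive identity component, so $A^{H_{\mathrm{red}}}$ is finitely generated, again by (F1). Finally, choose a power $q$ of $p$ such that every nilpotent element of $k[H]$ has $q$-th power zero. If $a\in A^{H_{\mathrm{red}}}$, then the coaction of $k[H]$ sends $a$ to $a\otimes1$ modulo the nilradical of $k[H]$, and hence $a^q\in A^H$. By (F3), $A^H$ is finitely generated.

For the last statement, choose a faithful $H$-module $V'$ and embed $H$ in $G=GL(V)\times GL(V')$, which acts on $A=k[V]$ through the first factor.
\end{proof}

\begin{remark}
By \cite{T}, the theorem is false for $H=\Ga^3$. Our argument says nothing about unipotent radicals of dimension two.
\end{remark}

In good characteristic, \cite[Proposition 4.3]{So} identifies the exponential of a non-zero $[p]$-nilpotent element with a root subgroup in one of the good $A_1$ subgroups of Seitz \cite{Sei}. Example \ref{four} shows that a product of Frobenius twists of exponentials need not come from $SL_2$. It does so in the limit, however, and this requires no condition on $p$.

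\begin{thm}
Let $\varphi:\Ga\to G$ be a homomorphism. There is a homomorphism $\rho:SL_2\to G$ such that, with $\lambda=\rho\circ\tau$,
$$\lim_{c\to\infty}\lambda(c)\,\varphi(c^2t)\,\lambda(c)^{-1}=\rho(x_-(t))\qquad\text{for all } t\in k.$$
\end{thm}

\begin{proof}
Let $M$ be a faithful $G$-module, viewed as a $\Ga$-module through $\varphi$, and put $O=k[[z^{-1}]]$. By the Cartan decomposition \cite{BT}, we can write $\varphi(z)=k_1\lambda(z)k_2$ in $G(k((z^{-1})))$, where $k_1,k_2\in G(O)$ and $\lambda$ is a cocharacter of $G$. After conjugating $\lambda$ by an element of $G(k)$, we may assume that $k_2(\infty)=1$. Let $M(m)$ be the weight spaces of $\lambda$.

In Proposition \ref{unique} we may allow $h$ to range over $M\otimes O$, since terms of sufficiently negative degree do not affect the condition. Putting $h'=k_2h$, we see that $W_r$ consists of the vectors $h'(\infty)$ with $h'\in M\otimes O$ and $\lambda(z)h'\in z^r(M\otimes O)$. Therefore
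$$W_r=\bigoplus_{m\le r}M(m).$$
We use $\lambda$ to identify $\gr M$ with $M$, and let $\rho:SL_2\to GL(M)$ be the action on $\gr M$. Then $\rho\circ\tau=\lambda$.

Each $D_j$ is a sum of components of $\lambda$-weight at most $-2j$, and the component of weight $-2j$ is the coefficient of $t^j$ in $\rho(x_-(t))$. This gives the stated limit in $GL(M)$. As $G$ is closed in $GL(M)$, it follows that $\rho(B)\subseteq G$. Hence $\rho$ induces a morphism from $SL_2/B=\mathbb{P}^1$ to the affine variety $GL(M)/G$. This morphism is constant, so $\rho(SL_2)\subseteq G$.
\end{proof}

\begin{thebibliography}{MFK}

\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local, I}, Publ. Math. IH\'ES 41 (1972).

\bibitem[DM]{DM} E. Dufresne and A. Maurischat, \emph{On the finite generation of additive group invariants in positive characteristic}, J. Algebra 324 (2010).

\bibitem[Fa]{Fa} A. Fauntleroy, \emph{On Weitzenb\"ock's theorem in positive characteristic}, Proc. Amer. Math. Soc. 64 (1977).

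\bibitem[Fr]{Fr} G. Freudenburg, \emph{Algebraic Theory of Locally Nilpotent Derivations}, 2nd ed., Springer, 2017.

\bibitem[G]{G} F. Grosshans, \emph{Algebraic Homogeneous Spaces and Invariant Theory}, Lecture Notes in Math. 1673, Springer, 1997.

\bibitem[H]{H} W. Haboush, \emph{Reductive groups are geometrically reductive}, Ann. of Math. 102 (1975).

\bibitem[J]{J} J. C. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Ku]{Ku} K. Kurano, \emph{Positive characteristic finite generation of symbolic Rees algebras and Roberts' counterexamples to the fourteenth problem of Hilbert}, Tokyo J. Math. 16 (1993).

\bibitem[L]{L} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[Ma]{Ma} S. Maguire, arXiv preprint on invariants of $\Ga$-representations in positive characteristic (cited from memory).

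\bibitem[Mu]{Mu} S. Mukai, \emph{Counterexample to Hilbert's fourteenth problem for the 3-dimensional additive group}, RIMS preprint 1343 (2001).

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty, and F. Kirwan, \emph{Geometric Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem[N]{N} M. Nagata, \emph{Invariants of a group in an affine ring}, J. Math. Kyoto Univ. 3 (1964).

\bibitem[R]{R} R. W. Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. 9 (1977).

\bibitem[Sei]{Sei} G. Seitz, \emph{Unipotent elements, tilting modules, and saturation}, Invent. Math. 141 (2000).

\bibitem[Ses]{Ses} C. S. Seshadri, \emph{On a theorem of Weitzenb\"ock in invariant theory}, J. Math. Kyoto Univ. 1 (1962).

\bibitem[So]{So} P. Sobaje, \emph{Exponentiation of commuting nilpotent varieties}, J. Pure Appl. Algebra 219 (2015).

\bibitem[SFB]{SFB} A. Suslin, E. Friedlander, and C. Bendel, \emph{Infinitesimal 1-parameter subgroups and cohomology}, J. Amer. Math. Soc. 10 (1997).

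\bibitem[T]{T} B. Totaro, \emph{Hilbert's 14th problem over finite fields and a conjecture on the cone of curves}, Compos. Math. 144 (2008).

\bibitem[W]{W} R. Weitzenb\"ock, \emph{\"Uber die Invarianten von linearen Gruppen}, Acta Math. 58 (1932).

\end{thebibliography}

\end{document}
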